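\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}
\newcommand{\val}{\mathop{\mathrm{val}}\nolimits}

\title{On the real numbers which are dynamical degrees of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every real period $\lambda\geq 2$, in the sense of Kontsevich and Zagier, is a dynamical degree of a rational self-map of a projective space defined over $\Q$. In particular, $\pi$ and all real algebraic numbers $\geq 2$ are dynamical degrees, and an algebraic dynamical degree need not be an algebraic integer. The same construction shows that no algorithm can decide whether a rational self-map of $\P^{10}$ has distinct consecutive dynamical degrees.
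\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F80, 32H50 (primary), 14E05, 11J81, 03D35 (secondary).

\section{Introduction}

Let $f$ be a dominant meromorphic self-map of a compact K\"ahler manifold $(X,\omega)$ of dimension $k$. For $0\leq p\leq k$, put
$$\lambda_p(f^n):=\int_X (f^n)^*(\omega^p)\wedge\omega^{k-p}
\qquad\text{and}\qquad d_p(f):=\lim_{n\to\infty}\lambda_p(f^n)^{1/n}.$$
The limit exists and is invariant under bi-meromorphic conjugacy \cite{RS,DS1,DS2}. It is the {\it dynamical degree of order $p$} of $f$. The last one, $d_k(f)$, is the topological degree, and the function $p\mapsto\log d_p(f)$ is concave. When $f$ preserves a fibration, these numbers are given by the product formula of Dinh, Nguy\^en and Truong \cite{DN,DNT}. In general they are hard to compute, and two basic questions arise. Which real numbers are dynamical degrees? How can one recognize the maps with distinct consecutive dynamical degrees, which are singled out in \cite{DNT} as the dynamically interesting ones?

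If $f$ is holomorphic, $d_p(f)$ is the spectral radius of an integer matrix, hence an algebraic integer. The degree $d_1$ is also an algebraic integer for birational maps of surfaces \cite{DF} and for polynomial maps of the plane \cite{FJ}. In the other direction, Blanc and van Santen \cite{BvS} realized as a dynamical degree every algebraic integer $\geq 1$ which is at least as large as the moduli of its conjugates. Bellon and Viallet \cite{BV} conjectured that $d_1$ is always an algebraic integer. This was disproved by Bell, Diller and Jonsson \cite{BDJ}, and with Krieger for birational maps \cite{BDJK}. Their transcendental examples are roots of power series attached to an irrational rotation, and the value cannot be prescribed. There are also general restrictions: the dynamical degrees of rational maps form a countable set \cite{BF,Urech}, and Xie \cite{Xie} gave an algorithm computing them to any precision. To our knowledge, no algebraic number other than an algebraic integer, and no classical transcendental constant, was known to be a dynamical degree.

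We call {\it real period} a number of the form
\begin{equation}\label{eq_period}
\int_{[0,1]^d}\psi(x)\,dx,
\end{equation}
where $\psi$ is a real analytic function near the cube which is algebraic over $\Q(x_1,\ldots,x_d)$. These numbers form a $\Q$-algebra, which contains the real algebraic numbers and $\pi=\int_0^1 4\,dx/(1+x^2)$. They are exactly the real numbers which are periods in the sense of Kontsevich and Zagier \cite{KZ}. Indeed, any such period is the integral over a cube of an algebraic function holomorphic near the closed unit polydisc, see \cite[\S2.2]{Ayoub} and \cite[Ch.~12]{HMS}, and one takes the real part. Our proofs use only the form (\ref{eq_period}). The main result is the following.

\begin{theorem}\label{th_main}
Let $\lambda\geq 2$ be a real period. Then there are an integer $k$ and a dominant rational map $f:\P^k\to\P^k$, defined over $\Q$, such that
$$d_{k-1}(f)=\lambda\qquad\text{and}\qquad d_k(f)=2.$$
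\end{theorem}

\begin{corollary}\label{cor_main}
Every real algebraic number $\geq 2$ is a dynamical degree of a rational self-map of a projective space. So is $\pi$.
\end{corollary}

Thus a dynamical degree can be a rational number which is not an integer, such as $5/2$, or be smaller than one of its conjugates, such as $4-\sqrt2$. Our second result shows that the second question above has no effective answer.

\begin{theorem}\label{th_undecidable}
There is no algorithm which, given a dominant rational map $f:\P^{10}\to\P^{10}$ with rational coefficients, decides whether the consecutive dynamical degrees of $f$ are distinct. This remains true for maps which are known to satisfy either $d_9(f)=d_{10}(f)$ or $d_0(f)<d_1(f)<\cdots<d_{10}(f)$.
\end{theorem}

The maps we construct are not invertible, and in Theorem \ref{th_main} the dimension depends on $\lambda$. We do not treat the numbers in $(1,2)$, the first dynamical degree, or birational maps.

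The paper is organized as follows. The degree $d_{k-1}$ measures the growth of the inverse images of a line. In Section \ref{section_line}, we construct maps for which this growth can be computed by counting zeros and poles on these curves. Counting of this kind is familiar for birational maps \cite{Halburd}, and a renewal equation also underlies \cite{BDJ}. The new feature is that a point has several preimages, so that the zeros of one coordinate branch and follow a Markov chain. This chain can be programmed, and its hitting probabilities determine $d_{k-1}$.

In Section \ref{section_languages}, we program it to produce a given period. The tools there are classical: the encoding of computations by word equations and matrices \cite{Post,Paterson}, the extraction of digits by modular exponentiation \cite{BBP}, and the exact simulation of constants with a fair coin, in the spirit of \cite{MP,FPS}. The theorems are proved in Section \ref{section_proofs}. An analogous realization theorem for entropies of multidimensional subshifts is due to Hochman and Meyerovitch \cite{HM}.

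\section{Calculus on the inverse images of a line}\label{section_line}

Fix integers $I\geq2$, $q\geq1$, $\delta\geq2$, $N\geq5$ and $R\geq M\geq1$, and put
$$e:=2\delta,\qquad k:=2R+4,\qquad \Delta:=Iq^k.$$
Fix also a point $w^0\in\Q^R$ and a polynomial map $\Phi:\C\times\C^R\to\C^R$ of degree at most $\delta$ with rational coefficients.

These data define a Markov chain on $\C^R$. A {\it random root} of a vector is obtained by replacing each coordinate with one of its $q$-th roots, chosen uniformly. Let $c_0$ be a random root of $w^0$. Let $c_{r+1}$ be a random root of $\Phi(\epsilon_{r+1},c_r)$, where $\epsilon_{r+1}$ is uniform in $\{0,\ldots,I-1\}$. All choices are independent. Denote by $\pi_r\in[0,M]$ the expected number of zeros among the first $M$ coordinates of $c_r$.

The same data define a rational map. Use coordinates $z=(x,s,t,v,w,y)$ on $\C^k\subset\P^k$, with $x,s,t,v\in\C$ and $w,y\in\C^R$. Put $P(s):=s(s-1)\cdots(s-I+1)$ and
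$$B:=1+xv+x^e,\qquad Z_i:=x+x^N+w_i^2\quad(1\leq i\leq M).$$
Consider the following relations between two points $z$ and $z'$, where $B$ and $Z_i$ are evaluated at $z$:
\begin{equation}\label{eq_system}
\begin{aligned}
x'&=xB, & P(s')&=xs, & w'&=w^0+B\big(\Phi(s',w)-w^0+xy\big),\\
t'&=B, & v'&=t+\sum_{i=1}^M\frac{x}{Z_i},\qquad & y'&=w.
\end{aligned}
\end{equation}
They can be solved rationally for $z$. We get $x=x'/t'$ and $w=y'$, and then $s,t,v,y$, dividing only by $x$, $t'$ and the $Z_i$. A generic $z$ corresponds to $I$ points $z'$. So $f_0:z'\mapsto z$ is a dominant rational map of topological degree $I$. Let $m_q$ be the map raising each coordinate to the power $q$, and define
$$f:=f_0\circ m_q.$$
This map is defined over $\Q$ and $d_k(f)=\Delta$. We write $z''$ for a preimage of $z$ by $f$, so that $z'=m_q(z'')$. Let $U\subset\C^k$ be the set of points $z''$ where $x'$, $t'$ and the $Z_i(x'/t',y')$ do not vanish. Then $f:U\to\C^k$ is regular.

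\begin{proposition}\label{prop_degree}
We have $d_{k-1}(f)=\Delta\nu/q$, where $\nu$ is the unique solution in $(1,\infty)$ of
\begin{equation}\label{eq_nu}
\nu^2-(e+1)\nu=MN-(1-\nu^{-1})\sum_{r\geq0}\pi_r\nu^{-r}.
\end{equation}
\end{proposition}

The proof needs some preparation. Let $\Sigma$ be the set of points $z\in\C^k$ with $x\neq0$ which satisfy one of the following conditions.
\begin{itemize}
\item At least two of the functions $B,Z_1,\ldots,Z_M$ vanish at $z$.
\item We have $B\neq0$, some $Z_i$ vanishes at $z$, and $Z_j(x'',w'')=0$ for some $j$ and some choice of $s'$ and of the roots $x'',w''$.
\end{itemize}
The second condition makes sense because $x',s',w'$ are defined even where $Z_i=0$. We have $\dim\Sigma\leq k-2$. For the first condition, this is because $B$ is the only one of these functions involving $v$, and $Z_i$ the only one involving $w_i$. For the second, fix all coordinates on $\{Z_i=0\}$ except $y_j$. Then $s'$ and $x''$ have finitely many possible values, hence so do $w''_j$ and $w'_j$. Since $xB\neq0$, so does $y_j$.

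Put $\Sigma_0:=\Sigma$ and $\Sigma_{n+1}:=f(\Sigma_n\cap U)$. These are constructible sets of dimension at most $k-2$. Choose a very general line $L\subset\P^k$. It misses all the $\Sigma_n$, and the function $x$ has a simple zero and a simple pole on it. Let $C_n$ be the normalization of the strict inverse image of $L$ by $f^n$. It is a compact Riemann surface, possibly disconnected, and $f$ induces a ramified covering $C_{n+1}\to C_n$ of degree $\Delta$. We regard the coordinates of $z$ as meromorphic functions on $C_n$, and those of $z'$ and $z''$ as meromorphic functions on $C_{n+1}$. For the Fubini--Study form of mass $1$, the number $\lambda_{k-1}(f^n)$ is the degree of the inverse image of $L$, see \cite{RS}. Therefore,
\begin{equation}\label{eq_degree}
\lambda_{k-1}(f^n)=\sum_{\xi\in C_n}\big(\text{largest order of a pole of a coordinate of $z$ at $\xi$}\big).
\end{equation}

We say that a point $\xi\in C_n$ is
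\begin{itemize}
\item {\it ordinary} if all coordinates are holomorphic at $\xi$ and $x(\xi)\neq0$;
\item {\it marked} if all coordinates are holomorphic at $\xi$, $x(\xi)=0$, and each coordinate of $w-w(\xi)$ is divisible by $x$ near $\xi$;
\item {\it waiting} if $v$ has a pole at $\xi$, the other coordinates are holomorphic, and $x,Z_1,\ldots,Z_M$ do not vanish at $\xi$;
\item {\it polar} if $x$ has a pole at $\xi$, of order $a$ say, while $s,t,v$ have poles of order at most $a$ and $w,y$ have poles of order at most $2a$.
\end{itemize}

\begin{lemma}\label{lemma_types}
Every point $\xi\in C_n$ is of one of these four types. Let $\eta\in C_{n+1}$ lie above $\xi$.
\begin{enumerate}
\item If $\xi$ is polar, with $a$ as above, then $B$ and $Z_i$ have poles of orders $ea$ and $Na$ at $\xi$, and $\eta$ is polar.
\item If $\xi$ is waiting, then $B$ and $v$ have poles of the same order at $\xi$, and $\eta$ is polar.
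\item If $\xi$ is marked, then $B(\xi)=1$. The order of $Z_i$ at $\xi$ is $\ord_\xi x$ if $w_i(\xi)=0$, and is $0$ otherwise. The point $\eta$ is marked.
\item If $\xi$ is ordinary, then at most one of $B,Z_1,\ldots,Z_M$ vanishes at $\xi$. If none does, $\eta$ is ordinary. If $B$ does, $\eta$ is marked and $w'(\eta)=w^0$. If $Z_i$ does, $\eta$ is waiting and $\ord_\eta v'=-\ord_\eta Z_i$.
\end{enumerate}
\end{lemma}

\proof
The line $C_0=L$ has one polar point and one marked point, and its other points are ordinary. We proceed by induction on $n$. Passing from $z'$ to $z''$ divides all orders of zeros and poles by $q$. It also preserves the divisibility required at a marked point. Indeed, if $w'_i(\eta)\neq0$, then $w''_i-w''_i(\eta)$ and $w'_i-w'_i(\eta)$ have the same order. If $w'_i(\eta)=0$, the orders of $w'_i$ and $x'$ are both divided by $q$. So we can work with $z'$, except for the condition on the $Z_j$ at a waiting point.

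1) Since $e\geq4$ and $N\geq5$, the terms $x^e$ and $x^N$ dominate in $B$ and $Z_i$. In particular, $x/Z_i$ is holomorphic. Now let $a$ denote the order of the pole of $x$ at $\eta$. Then $x'$ and $t'$ have poles of orders $(e+1)a$ and $ea$. The orders of the poles of $s',v',y',w'$ are at most $2a/I$, $a$, $2a$ and $ea+2\delta a=2ea$ respectively. Hence $\eta$ is polar.

2) The functions $B$, $x'$ and $t'$ have poles of the same order as $v$, and $w'$ has a pole of at most this order. The coordinates $s',v',y'$ are holomorphic. Hence $\eta$ is polar.

3) Clearly $B\equiv1$ modulo $x$. If $w_i(\xi)\neq0$, then $Z_i(\xi)\neq0$. Otherwise $x$ divides $w_i$, and $Z_i/x$ is holomorphic with value $1$ at $\xi$. So all coordinates of $z'$ are holomorphic, and $x'/x$ is a unit. The roots of $P$ are simple, so $s'\equiv\epsilon$ modulo $x$ for some $\epsilon\in\{0,\ldots,I-1\}$. It follows that
\begin{equation}\label{eq_step}
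w'\equiv\Phi(\epsilon,w(\xi))\quad\text{modulo } x,
\end{equation}
and $\eta$ is marked.

4) By the induction hypothesis, the images of $\xi$ in $C_{n-1},\ldots,C_0$ are ordinary points at which $B$ and the $Z_i$ do not vanish. So $z(\xi)$ and its first $n-1$ images by $f$ belong to $U$ if $n\geq1$. Since $L$ misses $\Sigma_n$, we deduce that $z(\xi)\notin\Sigma$. This gives the first assertion. It also shows that $Z_j(x'',w'')\neq0$ at $\eta$ for all $j$ when some $Z_i$ vanishes at $\xi$. The rest is read from (\ref{eq_system}), noting that $B$ divides $w'-w^0$.
\endproof

We now count the points of $C_n$, multiplying all orders by $(q/\Delta)^n$. With this normalization, let $A_n$ be the total order of the poles of $x$, and $W_n$ the total order of the poles of $v$ at waiting points. The {\it mass} of a marked point is the normalized order of $x$ at this point. Let $\beta_n$ be the total mass of the marked points of $C_n$ lying above ordinary points of $C_{n-1}$, and put $\beta_0:=1$. Finally, let
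$$H_n:=\sum_{\xi\in C_n\text{ marked}}\text{mass}(\xi)\cdot\#\{i\leq M:\ w_i(\xi)=0\}.$$

\begin{lemma}\label{lemma_recurrence}
We have $W_0=0$ and, for $n\geq0$,
$$\beta_{n+1}=eA_n+W_n,\qquad W_{n+1}=MNA_n-H_n,$$
$$A_n=\sum_{j=0}^n\beta_j,\qquad H_n=\pi'_n+\sum_{j=1}^n\beta_j\pi_{n-j},$$
for some numbers $\pi'_n\in[0,M]$.
\end{lemma}

\proof
A meromorphic function on $C_n$ has as many zeros as poles. Pulling it back to $C_{n+1}$ and taking a $q$-th root does not change the normalized counts. By Lemma \ref{lemma_types}, the poles of $B$ have total order $eA_n+W_n$, and its zeros are all ordinary. They give the new marked points, whence the first identity. The poles of $Z_1,\ldots,Z_M$ have total order $MNA_n$. Their zeros at marked points contribute $H_n$, and the other zeros are ordinary and give the waiting points of $C_{n+1}$. This is the second identity.

Let $\xi$ be a marked point, and let $r_\eta$ be the ramification index at a point $\eta$ above it. The mass of $\eta$ is $r_\eta/\Delta$ times the mass of $\xi$. So the mass is conserved, and the third identity follows by counting the zeros of $x$. Choose $\eta$ with probability $r_\eta/\Delta$. This distribution is the limit of the uniform distributions on the nearby fibers. By (\ref{eq_step}) and the continuity of roots, $w''(\eta)$ is distributed as a random root of $\Phi(\epsilon,w(\xi))$ with $\epsilon$ uniform. In the same way, above a zero of $B$, the vector $w''(\eta)$ is distributed as a random root of $w^0$. Therefore, the marked points created on $C_j$ contribute $\beta_j\pi_{n-j}$ to $H_n$ for $1\leq j\leq n$. We call $\pi'_n$ the contribution of the marked point of $C_0$.
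\endproof

\noindent{\bf End of the proof of Proposition \ref{prop_degree}.}
Put $\kappa_1:=e$ and $\kappa_r:=e+MN-\pi_{r-2}$ for $r\geq2$. Lemma \ref{lemma_recurrence} gives
$$\beta_n=\gamma_n+\sum_{j=1}^{n-1}\kappa_{n-j}\beta_j\qquad(n\geq1),$$
where $\gamma_n$ and $\kappa_n$ belong to $[e,e+MN]$. With $\gamma(u):=\sum\gamma_nu^n$ and $\kappa(u):=\sum\kappa_nu^n$, we obtain
$$\sum_{n\geq1}\beta_nu^n=\frac{\gamma(u)}{1-\kappa(u)}.$$
The function $\kappa$ increases from $0$ to $\infty$ on $[0,1)$. So there is a unique $\nu>1$ with $\kappa(1/\nu)=1$, and the above series has radius of convergence $1/\nu$. Multiplying the equation $\kappa(1/\nu)=1$ by $\nu^2-\nu$ gives (\ref{eq_nu}). Moreover, $\limsup A_n^{1/n}=\nu$. By (\ref{eq_degree}), we have
$$A_n\leq(q/\Delta)^n\lambda_{k-1}(f^n)\leq2A_n+W_n\leq(2+MN)A_n,$$
and the proposition follows.
\hfill$\square$

\section{Calculus on languages and periods}\label{section_languages}

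We need a supply of Markov chains whose hitting probabilities can be prescribed. They will come from automata reading a sequence of random bits.

An {\it automaton} has finitely many states and finitely many registers containing rational numbers. It starts from a given state with given contents. When it reads a letter, it moves to a new state and applies to the registers an affine map with rational coefficients. Both depend only on the letter and on the current state. A word is {\it accepted} if the final state belongs to a given set and the registers then satisfy a given system of rational affine equations, which may depend on that state. The set of accepted words is called an {\it affine language}. Words are in the letters $0,1$ unless otherwise stated, and $|a|$ is the length of a word $a$.

Regular languages are affine. Registers can count letters, compute the value of an integer written in a fixed base, and be reset. Several automata can run in parallel.

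\begin{lemma}\label{lemma_linear}
Let $\Lc$ be an affine language. There are matrices $T_0,T_1$, a vector $\omega$ and a linear form $\ell$, all rational, such that for each word $a=a_1\ldots a_r$ the number $\ell(T_{a_r}\cdots T_{a_1}\omega)$ is non-negative, and vanishes exactly when $a\in\Lc$.
\end{lemma}

\proof
Represent the $i$-th state with contents $c$ by the vector having $(1,c)$ in its $i$-th block and zeros elsewhere. Each letter acts linearly on these vectors, and acceptance means that finitely many linear forms vanish. The sum of their squares is a linear form on the tensor square of this representation.
\endproof

The next lemma is the usual encoding of a computation by an equality between words.

\begin{lemma}\label{lemma_certificate}
Let $\Pc$ be a set of words in a finite alphabet which is decidable in polynomial time. One can attach to each $a\in\Pc$ a word $\gamma(a)$ in a larger alphabet, of length bounded by a polynomial in $|a|$, so that the language $\{a\,\#\,\gamma(a)\,\$:\ a\in\Pc\}$ is affine. Here, $\#$ and $\$$ are two letters used nowhere else.
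\end{lemma}

\proof
Take a deterministic one-tape Turing machine deciding $\Pc$ in polynomial time. Write its configurations as words in the usual way, with one blank appended at each step. The successor $c^+$ of a configuration $c$ can then be produced from left to right, with finite memory, while $c$ is read. Let $\gamma(a)$ be the list $c_0,\ldots,c_T$ of the configurations on input $a$, with separators, a special one announcing the last configuration.

Given such a list, the automaton checks with its states that each $c_j$ is well formed, that $c_T$ is accepting and that no earlier $c_j$ is halting. In two registers, it forms the lists $c_0,c_1,\ldots,c_T$ and $c(a),c_0^+,\ldots,c_{T-1}^+$, where $c(a)$ is the initial configuration on input $a$. They are stored as integers in a fixed base, with all letters coded by non-zero digits. The two integers are equal exactly when the list is the computation on $a$.
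\endproof

Let $D\geq4$ be a power of $2$. For a language $\Kc$, put
$$\langle\Kc\rangle:=\sum_{a\in\Kc}D^{-|a|}.$$
We say that a real number $\theta$ is {\it $D$-representable} if $\theta-\langle\Kc\rangle\in\Q$ for some affine language $\Kc$. For $n\in\N^J$, write $|n|:=\sum n_j$, $n!:=\prod n_j!$ and $h^n:=\prod h_j^{n_j}$.

\begin{lemma}\label{lemma_series}
For each $J\geq1$, there is $\eta=\eta(J,D)\in(0,1/J)$ with the following property. Let $h_1,\ldots,h_J$ be rational numbers in $[0,\eta]$. Let $\varphi:\N^J\to\Q$ be bounded and computable in polynomial time, integers being written in binary. Then
\begin{equation}\label{eq_series}
S:=\sum_{n\in\N^J}\frac{|n|!}{n!}\,h^n\varphi(n)
\end{equation}
is $D$-representable.
\end{lemma}

\proof
Choose $\kappa$ with $2^\kappa>JD$ and put $\eta:=D^{-\kappa-2}$. Assign distinct words of length $\kappa$, called {\it headers}, to the pairs $(j,\alpha)$ with $1\leq j\leq J$ and $0\leq\alpha<D$. Reserve one more word of this length as a {\it stop sign}. Expand in base $D$
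$$D^{\kappa+1}h_j=\sum_{i\geq0}h_{j,i}D^{-i-1}.$$
A {\it factor of index $j$} is a word consisting of the header of some $(j,\alpha)$ followed by $0^i1$, where $\alpha<h_{j,i}$. As the digits $h_{j,i}$ are eventually periodic, these words form a regular language. The sum of $D^{-|b|}$ over the factors $b$ of index $j$ is $Dh_j$.

Adding an integer to $\varphi$ changes $S$ by a rational number, so we assume $\varphi\geq0$. Write $\varphi(n)=\sum_{t\geq0}\varphi_t(n)D^{-t}$, where $\varphi_0(n)$ is the integer part and the other $\varphi_t(n)$ are the digits. If $\varphi(n)=A/A'$ and $t\geq1$, the digit $\varphi_t(n)$ is determined by $D^{t-1}A$ modulo $A'$. By repeated squaring, it is computable in time polynomial in the binary lengths of $n$ and $t$. So we can apply Lemma \ref{lemma_certificate} to the set of triples $a=(n,t,\alpha)$ with $0\leq\alpha<\varphi_t(n)$, written in binary without leading zeros.

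Code the letters of $a\,\#\,\gamma(a)\,\$$ by binary words of a fixed length, and put the stop sign in front. Since $\alpha$ is bounded, the resulting word has length bounded by a polynomial in $\log(|n|+t+2)$. Hence there is $n_0$ such that this length is at most $|n|+t$ whenever $|n|\geq n_0$. In this case, we complete the word with zeros to obtain a word $\sigma(n,t,\alpha)$ of length exactly $|n|+t$.

Let $\Kc$ be the set of words $b_1\cdots b_{|n|}\,\sigma(n,t,\alpha)$, where $|n|\geq n_0$, $\alpha<\varphi_t(n)$, and the $b_i$ are factors, exactly $n_j$ of which have index $j$. Such a word can be parsed in only one way, and this is done with finitely many states. The language $\Kc$ is affine. Indeed, registers count the factors of each index and the letters from the stop sign on. Other registers evaluate the binary numbers $n_j$ and $t$, and run the automaton of Lemma \ref{lemma_certificate}. All the required conditions are affine equations between them. Finally,
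$$\langle\Kc\rangle=\sum_{|n|\geq n_0}\frac{|n|!}{n!}(Dh)^n\sum_{t\geq0}\varphi_t(n)D^{-|n|-t}
=\sum_{|n|\geq n_0}\frac{|n|!}{n!}h^n\varphi(n).$$
This differs from $S$ by a rational number.
\endproof

To apply this to periods, we use the local description of algebraic analytic functions which goes back to Artin and Mazur \cite{AM}.

\begin{lemma}\label{lemma_etale}
Let $\psi$ be as in (\ref{eq_period}) and $x^0\in[0,1]^d$. There are polynomials $F,G\in\Q[x,y]$ in $d+1$ variables and a real analytic function $y(x)$ near $x^0$ such that
$$F(x,y(x))=0,\qquad\partial_yF(x,y(x))\neq0,\qquad\psi(x)=\frac{G(x,y(x))}{\partial_yF(x,y(x))}.$$
\end{lemma}

\proof
Let $\mathcal A$ be the integral closure of $\Q[x]$ in the field $\Q(x,\psi)$, and $V$ the associated normal variety, which is finite over the affine space. The elements of $\mathcal A$ are meromorphic and locally bounded near $x^0$ in $\C^d$, hence holomorphic. They define a local holomorphic section $\sigma$ of $V(\C)\to\C^d$. As a normal variety is analytically irreducible at each point, the image of $\sigma$ is a neighbourhood of $\sigma(x^0)$. So the projection is a local isomorphism there. The rational function $\psi$ on $V$ is holomorphic at this point, hence regular. Thus $\psi=g_1/g_2$ with $g_i\in\mathcal A$ and $g_2(x^0)\neq0$.

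Choose $y\in\mathcal A$ which generates the field over $\Q(x)$ and separates the points of $V(\C)$ above $x^0$. A general rational linear combination of generators of $\mathcal A$ has these properties. Its minimal polynomial $F_0\in\Q[x,y]$ has a simple root at $y(x^0)$ when $x=x^0$. The classical inclusion $\partial_yF_0\cdot\mathcal A\subset\Q[x,y]$ allows us to write $\partial_yF_0\cdot g_i=G_i(x,y)$ with $G_i$ polynomial. We take $F:=G_2F_0$ and $G:=G_1\partial_yF_0$.
\endproof

\begin{proposition}\label{prop_representable}
Every real period is $D$-representable for every power $D\geq4$ of $2$.
\end{proposition}

\proof
Cover $[0,1]^d$ by finitely many open sets, each relatively compact in a neighbourhood given by Lemma \ref{lemma_etale}. Let $\rho$ be the inverse of a large integer, and divide $[0,1]^d$ into cubes $a+\rho^2[0,1]^d$. Each of them lies in one of these open sets. The estimates below are uniform with respect to the cube.

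Choose $b\in\Q$ with $|b-y(a)|\leq\rho^2$ and put $c:=\partial_yF(a,b)$. This rational number is bounded away from $0$, and $F(a,b)=O(\rho^2)$. By Taylor's formula,
$$F(a+\rho^2\xi,\,b+\rho\zeta)=c\rho\zeta\,\big(1-h(\xi,\zeta)\big),$$
where $h\in\Q[\xi,\zeta,\zeta^{-1}]$ has coefficients $O(\rho)$. The number $J$ of its possible monomials does not depend on $\rho$. We fix $\rho$ so small that all coefficients of $h$ have modulus at most $\eta(J,D)$. Then $|h|<1$ for $\xi\in[0,1]^d$ and $|\zeta|=1$. By Rouch\'e's theorem, the left hand side has exactly one zero in $\{|\zeta|<1\}$. For $\rho$ small, this zero corresponds to $y(a+\rho^2\xi)=b+O(\rho^2)$. The residue formula gives
$$\psi(a+\rho^2\xi)=\frac1{2\pi i}\int_{|\zeta|=1}g(\xi,\zeta)\sum_{m\geq0}h(\xi,\zeta)^m\,\frac{d\zeta}{\zeta},$$
where $g:=c^{-1}G(a+\rho^2\xi,b+\rho\zeta)\in\Q[\xi,\zeta]$.

Write $h=\sum_jh_j\mu_j$ with $h_j\geq0$, each $\mu_j$ being a monomial with coefficient $\pm1$. The integral of $\psi$ over the small cube is then the series (\ref{eq_series}) with
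$$\varphi(n):=\rho^{2d}\int_{[0,1]^d}\Big(\text{coefficient of $\zeta^0$ in }g\prod_j\mu_j^{n_j}\Big)\,d\xi.$$
Since $\int\xi^md\xi=\prod(m_i+1)^{-1}$, the function $\varphi$ is bounded and computable in polynomial time.

So the period is a finite sum $S_1+\cdots+S_m$ of series as in Lemma \ref{lemma_series}. Each $D^mS_i$ is also such a series, hence is represented by an affine language $\Kc_i$. Put distinct prefixes of length $m$ in front of the $\Kc_i$. The union of the languages thus obtained is affine and represents the sum.
\endproof

A word of a language $\Lc$ is {\it minimal} if none of its proper prefixes belongs to $\Lc$. For $\Lambda\geq2$, define
$$F_\Lc(\Lambda):=\sum_{a\in\Lc\text{ minimal}}\Lambda^{-|a|}.$$
The equation (\ref{eq_nu}) involves such sums in the base $\Lambda=2\nu$, whereas Proposition \ref{prop_representable} provides sums in an integer base $D$. The following result, the main one of this section, changes the base. The idea is to build a family of trees whose total weight in base $\Lambda$ is exactly $\Lambda^2/D$.

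\begin{proposition}\label{prop_language}
Let $\Lambda\geq2$ be a real period and $r$ an integer with $2^r\geq2\Lambda$. Let $\tau\in\Q[\Lambda,\Lambda^{-1}]$ satisfy $0\leq\tau<\Lambda^{-r}$. Then there is an affine language $\Lc$ with $F_\Lc(\Lambda)=\tau$.
\end{proposition}

\proof
Fix a power $D$ of $2$ with $D>\Lambda^{r+2}$. Put $\tau_1:=\tau$, $\tau_2:=\Lambda^2/D$ and $m:=\lfloor\Lambda\rfloor+D$.

We first claim that any real period $\theta\in[0,\Lambda)$ is a sum of $m$ numbers $\langle\Kc\rangle$, where the $\Kc$ are affine languages, possibly empty. We may assume $\theta>0$. Take $\Kc$ from Proposition \ref{prop_representable} and remove its short words so that $\langle\Kc\rangle\leq\theta$. Then $\theta-\langle\Kc\rangle$ is a rational number in $[0,\Lambda)$. Its integer part is obtained from at most $\lfloor\Lambda\rfloor$ copies of the language reduced to the empty word. Its fractional part is obtained from the $D-1$ regular languages $\{0^i:\ \text{the $i$-th digit is}\geq\alpha\}$, for $1\leq\alpha<D$. This proves the claim.

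Choose $n>r$ such that $2^n\geq2m$ and $\Lambda^n\tau\in\Q[\Lambda]$. For $i=1,2$, the greedy expansion in base $\Lambda$ gives
$$\tau_i=\sum_{j=r+1}^nd_{ij}\Lambda^{-j}+\Lambda^{-n-1}\theta_i,$$
with integers $0\leq d_{ij}<\Lambda$ and $0\leq\theta_i<\Lambda$. The number $\theta_i$ belongs to $\Q[\Lambda]$, so it is a real period. Write $\theta_i=\sum_{l=1}^m\langle\Kc_{il}\rangle$ using the claim. We have
$$\sum_{j>r}d_{ij}2^{-j}+m2^{-n}\leq\Lambda2^{-r}+\tfrac12\leq1.$$
By Kraft's inequality, there is a prefix code made of $d_{ij}$ words of length $j$ for each $j$, called {\it leaves}, and of $m$ further words $u_{i1},\ldots,u_{im}$ of length $n$. An {\it $i$-block} is either one of these leaves, which has {\it arity} $0$, or a word
$$u_{il}\;1a_1\,1a_2\cdots1a_j\;0\qquad\text{with } a_1\ldots a_j\in\Kc_{il},$$
which has arity $j$. Summing over the $i$-blocks $b$, define
$$\phi_i(y):=\sum_b\Lambda^{-|b|}y^{\text{arity}(b)}
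=\sum_jd_{ij}\Lambda^{-j}+\Lambda^{-n-1}\sum_{l=1}^m\sum_{a\in\Kc_{il}}\Big(\frac y{\Lambda^2}\Big)^{|a|}.$$
Since $\tau_2/\Lambda^2=1/D$, we have $\phi_1(\tau_2)=\tau_1$ and $\phi_2(\tau_2)=\tau_2$. Moreover, on $[0,\tau_2]$,
$$0\leq\phi_2'\leq m\Lambda^{-n-3}\sum_{j\geq1}j2^jD^{1-j}\leq8m\Lambda^{-n-3}\leq\tfrac12.$$
Hence $\phi_2$ is a contraction of this interval, and the iterates of $0$ converge to $\tau_2$.

Let $\Lc$ be the set of words $b_0b_1\cdots b_l$ with $l\geq0$, where $b_0$ is a $1$-block, the other $b_j$ are $2$-blocks, and the sum of the arities equals $l$. This language is affine. The end of each block is detected with finitely many states, and one register contains the sum of the arities minus $l$. In each block which is not a leaf, we run the linear representation of Lemma \ref{lemma_linear} on $a_1\ldots a_j$, add its value to an error register, and reset it. As these values are non-negative, the error vanishes exactly when all blocks are valid.

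The minimal words of $\Lc$ are those for which the relation on the arities holds for the first time at $l$. These are the {\L}ukasiewicz codes of the finite rooted plane trees whose root is labelled by a $1$-block and whose other vertices are labelled by $2$-blocks, the number of children of a vertex being the arity of its label. Give a tree the weight $\prod\Lambda^{-|b|}$, the product being over its labels. The trees of height less than $h$ labelled by $2$-blocks only have total weight equal to the $h$-th iterate of $0$ by $\phi_2$. So all such trees have total weight $\tau_2$. We conclude that $F_\Lc(\Lambda)=\phi_1(\tau_2)=\tau$.
\endproof

\section{Proof of the main results}\label{section_proofs}

We first specialize Proposition \ref{prop_degree} to the chains given by affine languages.

\begin{lemma}\label{lemma_map}
Let $\Lc_1,\ldots,\Lc_M$ be affine languages and let $\nu>1$ satisfy
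\begin{equation}\label{eq_target}
\nu^2-7\nu=5M-\sum_{i=1}^MF_{\Lc_i}(2\nu).
\end{equation}
Then there is a dominant rational self-map $f$ of some $\P^k$, defined over $\Q$, with $d_k(f)=2$ and $d_{k-1}(f)=2\nu$.
\end{lemma}

\proof
Take the direct sum of the representations given by Lemma \ref{lemma_linear}. We get $T_0,T_1,\omega$ and linear forms $\ell_1,\ldots,\ell_M$. Write $w=(w_1,\ldots,w_M,\widetilde w)$, where $\widetilde w$ belongs to the space of $\omega$. Put $T(s):=(1-s)T_0+sT_1$ and define
$$\Phi(s,w):=\big(w_1\ell_1(T(s)\widetilde w),\ldots,w_M\ell_M(T(s)\widetilde w),\,T(s)\widetilde w\big),$$
$$w^0:=(\ell_1(\omega),\ldots,\ell_M(\omega),\omega).$$
Apply Section \ref{section_line} with $I=2$, $q=1$, $\delta=3$ and $N=5$, so that $e=6$ and $\Delta=2$. For $i\leq M$, the $i$-th coordinate of $c_r$ vanishes exactly when some prefix of $\epsilon_1\ldots\epsilon_r$ belongs to $\Lc_i$. Thus $\pi_r$ is the sum of $2^{-|a|}$ over all $i$ and all minimal words $a\in\Lc_i$ of length at most $r$. It follows that
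$$(1-\nu^{-1})\sum_{r\geq0}\pi_r\nu^{-r}=\sum_{i=1}^MF_{\Lc_i}(2\nu).$$
So (\ref{eq_nu}) is the equation (\ref{eq_target}), and Proposition \ref{prop_degree} gives the result.
\endproof

\noindent{\bf Proof of Theorem \ref{th_main}.}
For $\lambda=2$, take the map $(x,y)\mapsto(x^2,y)$ on $\P^2$. Assume that $\lambda>2$. For a large integer $m$, put
$$\nu:=(\lambda/2)^m,\qquad\Lambda:=2\nu,\qquad M:=\Big\lceil\frac{\nu^2-7\nu}5\Big\rceil,\qquad r:=\lceil\log_2(2\Lambda)\rceil.$$
Then $\Lambda$ is a real period, and $5+r\Lambda\leq M$ if $m$ is large enough. The number $5M-\nu^2+7\nu$ belongs to $[0,5)$. Expand it in base $\Lambda$:
$$5M-\nu^2+7\nu=\sum_{j=0}^rd_j\Lambda^{-j}+\tau,$$
with integers $0\leq d_0\leq4$ and $0\leq d_j<\Lambda$ for $j\geq1$, and with $0\leq\tau<\Lambda^{-r}$. We have $\tau\in\Q[\Lambda,\Lambda^{-1}]$. Take $d_j$ copies of the language $\{0^j\}$ for each $j$, and one language given by Proposition \ref{prop_language} for $\tau$. This makes at most $M$ languages, and we complete the list with empty ones. Then (\ref{eq_target}) holds. By Lemma \ref{lemma_map}, there is a map $g$ on some $\P^l$ with $d_l(g)=2$ and $d_{l-1}(g)=2\nu$.

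It remains to extract a root. Define a self-map of $(\P^l)^m$ by
$$f(z_1,\ldots,z_m):=(g(z_m),z_1,\ldots,z_{m-1}).$$
Its topological degree is $2$, and $f^m=g\times\cdots\times g$. For a product of two maps, the formula of \cite{DN} and \cite[Theorem 1.1]{DNT} reads $d_p(g_1\times g_2)=\max_jd_j(g_1)d_{p-j}(g_2)$. With $k:=lm$, it gives
$$d_{k-1}(f)^m=d_{k-1}(f^m)=d_{l-1}(g)\,d_l(g)^{m-1}=2^m\nu=\lambda^m.$$
Since $(\P^l)^m$ is birational to $\P^k$ over $\Q$, the theorem follows.
\hfill$\square$

\bigskip

\noindent{\bf Proof of Corollary \ref{cor_main}.}
These numbers are real periods at least equal to $2$.
\hfill$\square$

\bigskip

\noindent{\bf Proof of Theorem \ref{th_undecidable}.}
An instance of Post's correspondence problem is a list of $I\geq2$ pairs $(\alpha_i,\alpha'_i)$, $0\leq i<I$, of non-empty words in the letters $1,2$. A solution is a non-empty sequence of indices with $\alpha_{i_1}\cdots\alpha_{i_r}=\alpha'_{i_1}\cdots\alpha'_{i_r}$. No algorithm decides whether a solution exists \cite{Post}.

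For a word $\alpha=a_1\ldots a_l$, put $\val(\alpha):=\sum a_j8^{j-1}$. The number $8^{-|\alpha|}\val(\alpha)$ determines $\alpha$, since its non-zero digits in base $8$ are the letters of $\alpha$ in reverse order. Let $q\geq8I$ be a power of $8$ which is divisible by all the $8^{|\alpha_i|}$ and $8^{|\alpha'_i|}$. Take $R=3$, $M=1$ and $w^0=(1,1,1)$, so that $k=10$. By Lagrange interpolation in the first variable, define $\Phi=(\Phi_2-\Phi_3,\Phi_2,\Phi_3)$ such that
$$\Phi_2(i,w)=\big(2^{\val(\alpha_i)}w_2\big)^{q/8^{|\alpha_i|}},\qquad
\Phi_3(i,w)=\big(2^{\val(\alpha'_i)}w_3\big)^{q/8^{|\alpha'_i|}}.$$
Its degree is at most $\delta:=I-1+q/8$, and $e=2\delta\leq q/2-2$. Put $N:=q(q-e-1)$, which is larger than $5$. The map $f$ of Section \ref{section_line} is computable from the instance.

Suppose that the chain has drawn the letters $i_1,\ldots,i_r$, and put $\alpha:=\alpha_{i_1}\cdots\alpha_{i_r}$ and $\alpha':=\alpha'_{i_1}\cdots\alpha'_{i_r}$. By induction on $r$, whatever roots are chosen, the second and third coordinates of $c_r$ have moduli
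$$2^{\,8^{-|\alpha|}\val(\alpha)}\qquad\text{and}\qquad2^{\,8^{-|\alpha'|}\val(\alpha')}.$$
The first coordinate of $c_0$ is non-zero. If that of $c_r$ vanishes for some $r\geq1$, these two moduli are equal, so $\alpha=\alpha'$. Conversely, if $\alpha=\alpha'$ and the positive roots are always chosen for the second and third coordinates, then the first coordinate of $c_r$ vanishes. This event has positive probability. Thus all the $\pi_r$ vanish exactly when the instance has no solution.

If there is no solution, (\ref{eq_nu}) reads $\nu(\nu-e-1)=q(q-e-1)$. So $\nu=q$ and $d_9(f)=\Delta=d_{10}(f)$. If there is a solution, then $\nu(\nu-e-1)<q(q-e-1)$, so $\nu<q$ and $d_9(f)<d_{10}(f)$. By log-concavity, the dynamical degrees of $f$ are then strictly increasing. An algorithm distinguishing these two cases would therefore solve Post's problem.
\hfill$\square$

\end{document}
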